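\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\w}{\mathfrak{w}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\der}{\mathrm{der}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Gal}{\mathrm{Gal}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}

\title[A Jacquet--Langlands isomorphism]{A Jacquet--Langlands isomorphism for completed cohomology in any rank}
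\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

{\it Abstract:} We construct a geometric Jacquet--Langlands correspondence between the spaces of $p$-adic automorphic forms of a definite unitary group in any number of variables and of its inner forms. It commutes with the whole group $G(\QQ_p)$, is integral, and involves no slope condition and no semisimplification. It shows that the new Hecke eigenspaces of the two groups have the same irreducible constituents at every point of the Hecke algebra, in characteristic $0$ or $p$. They are isomorphic wherever the Galois representation is irreducible and has maximal monodromy at the places of newness.

\section{Introduction}

Let $G$ be a definite unitary similitude group in $n\geq 2$ variables, $p$ any prime, and $G'$ a definite inner form of $G$ which differs from it at a finite set $\Sigma$ of split places prime to $p$ (the precise assumptions are in \S\ref{groups}). The $p$-adic automorphic forms which are new at $\Sigma$ form two Banach representations of the same group $G(\QQ_p)$, with unit balls $\Pi$ and $\Pi'$, on which a common Hecke algebra $\TT$ acts. We construct $\TT[G(\QQ_p)]$-linear maps
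$$j:\Pi\longrightarrow \Pi',\qquad j':\Pi'\longrightarrow\Pi$$
whose composites are explicit elements of $\TT$. It follows that $\Pi$ and $\Pi'$ are isomorphic near every point $x$ of $\TT$ whose Galois representation is irreducible with maximal monodromy at $\Sigma$ (Theorem \ref{main}). This includes all the classical points of trivial weight, and $x$ may have characteristic $p$. At an arbitrary point $x$, with no hypothesis at all, the eigenspaces $\Pi[x]$ and $\Pi'[x]$ have the same irreducible constituents (Theorem \ref{constituents}).

\smallskip

Chenevier \cite{Ch05} interpolated the Jacquet--Langlands correspondence by comparing Fredholm series, and pointed out that his argument applies to the unitary groups of \cite{Ch04}; see \cite{Ha} for a general form of it. That method sees only forms of finite slope, and only up to semisimplification. He asked whether the Hecke modules themselves are isomorphic (Q1), and whether the correspondence has a geometric origin (Q2). Our theorems answer the analogues of these two questions for unitary groups, the first one on the open set just described.

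\smallskip

The action of $G(\QQ_p)$ is what gives the statement its interest. The eigenspace $\Pi[x]$ is the standard candidate for a $p$-adic or mod $p$ Langlands correspondence for $\GL_n$ \cite{CEGGPS}, and a basic problem is to show that it does not depend on the global choices made to define it. For $\GL_2(\QQ_p)$ this follows from local-global compatibility \cite{Em11}. In general no local correspondence is available for comparison, and the trace formula gives access only to the locally algebraic vectors and to the semisimplified Jacquet module. We remove one of the global choices, that of the inner form, for every $n$ and whatever the behaviour of $p$ in the base field. We do not prove that $\Pi[x]$ depends only on the Galois representation at $p$. As in \cite{Ch05}, we treat only the Steinberg type at $\Sigma$.

\smallskip

The proof joins $G$ to $G'$ by a chain of inner forms which are alternately definite and of signature $(1,n-1)$. Each indefinite one has a Shimura variety with semistable reduction at $\Sigma$, and the deepest strata of its special fibres are the finite Shimura sets of its definite neighbours. We enter the cohomology of this variety at one place, apply an element of the global Galois group, and leave at another place. The round trip is a trace of the Galois representation. Since the maps are integral, it suffices to check this on classical forms with rational coefficients. This is why we need no vanishing theorem for torsion cohomology, no Ihara lemma, no multiplicity one and no hypothesis on the residual representation.

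\smallskip

For $n=2$, the use of bad reduction to compare quaternion algebras is due to Ribet \cite{Ri}. The closest earlier results known to us are Helm's comparison of character groups of Shimura curves \cite{He} and Newton's work on their completed cohomology \cite{Ne}. In higher rank, other geometric Jacquet--Langlands maps appear in \cite{XZ,LTXZZ,DHKZ}, and uniformization at $p$ itself is used in \cite{Sch}. The geometry below rests on the work of Kottwitz, Rapoport--Zink and Taylor--Yoshida, and the monodromy argument in Lemma \ref{curves} is adapted from Chai \cite{Chai}.

\medskip

{\bf Notations}: $p$ is a prime, $n\geq2$ and $d=n-1$. We fix a CM field $F=EF^+$, with $E$ imaginary quadratic and $F^+\neq\QQ$ totally real, and an embedding $\tau_0:F\to\mathbb{C}$. We put $\Gamma_F=\Gal(\overline F/F)$. The set $\Sigma$ consists of at least two places $w$ of $F$, lying over distinct odd primes $\ell_w\neq p$ which split completely in $F$. The set of conjugate places is $\overline\Sigma$, and $\AAA_f^\Sigma$ is the ring of finite adeles of $\QQ$ away from the $\ell_w$.

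For each $\w\in\Sigma\cup\overline\Sigma$ we fix an embedding $\overline F\to\overline{F_\w}$ and an element $\gamma_\w$ of the inertia group whose image generates $\ZZ_p(1)$. We set
$$\nu_\w=(\gamma_\w-1)^{d}\in\ZZ[\Gamma_F].$$

\section{Linked Hecke modules}\label{linked}

Let $\mathcal G$ be a $p$-adic Lie group and $\Lambda$ the Iwasawa algebra of a compact open subgroup; this ring is noetherian. An {\it admissible lattice} is a $p$-adically complete, $p$-torsion free $\ZZ_p[\mathcal G]$-module $\Pi$ such that the $\Pi/p^k$ are smooth and admissible. Its dual $M=\Hom(\Pi,\ZZ_p)$ is finitely generated over $\Lambda$. We use freely the duality of \cite{ST}.

Let $\TT$ be a complete semilocal noetherian $\ZZ_p$-algebra with finite residue fields, acting on $\Pi$ by $\mathcal G$-endomorphisms. A {\it point} $x$ of $\TT$ is a maximal ideal of $\T T$, or the contraction of a maximal ideal of $\TT[1/p]$. We write $\Pi[x]$ for the subspace killed by $x$ in $\Pi/p$ in the first case, and in $\Pi[1/p]$ in the second. Its dual is $M/xM$, respectively $(M/xM)[1/p]$.

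\smallskip

{\bf Definition:} Let $\Pi,\Pi'$ be two such modules. An element $t\in\TT$ {\it links} them if there are $\TT[\mathcal G]$-linear maps $j:\Pi\to\Pi'$ and $j':\Pi'\to\Pi$ with $j'j=t$ and $jj'=t$.

\smallskip

If $t$ links $\Pi$ and $\Pi'$, and $t'$ links $\Pi'$ and $\Pi''$, then $tt'$ links $\Pi$ and $\Pi''$.

\begin{prop}\label{AR}
Let $\mathfrak a$ be the ideal generated by the elements linking $\Pi$ and $\Pi'$. Assume that $\mathfrak a\Pi[1/p]$ is dense in $\Pi[1/p]$, and likewise for $\Pi'$. Then for every point $x$, the representations $\Pi[x]$ and $\Pi'[x]$ have the same irreducible subquotients and the same Gelfand--Kirillov dimension. One has finite length if and only if the other does.
\end{prop}

{\it Proof:} Choose linking elements $t_i=j'_ij_i$, $1\leq i\leq s$, which generate $\mathfrak a$. An element of the kernel of
$$M\longrightarrow N:=(M')^{s},\qquad \mu\mapsto(\mu\circ j'_i)_i,$$
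vanishes on $\mathfrak a\Pi$, hence is zero. We view $M$ as a submodule of $N$.

Let central variables $X_1,\dots,X_g$ act on $\bigoplus_k x^kN$ through generators of $x$. This graded module is finitely generated over the noetherian ring $\Lambda[X_1,\dots,X_g]$, and therefore so is its submodule $\bigoplus_k(M\cap x^kN)$. Thus $M\cap x^kN\subset xM$ for large $k$, and $M/xM$ is a subquotient of $N/x^kN$. The latter has a finite filtration whose graded pieces are quotients of finite powers of $M'/xM'$. All these modules are finitely generated over $\Lambda$ and all the maps commute with $\mathcal G$. The proposition follows by duality and symmetry. $\square$

\section{$p$-adic automorphic forms}

\subsection{The groups}\label{groups}

A central simple $F$-algebra $B$ of degree $n$ with an involution $\#$ of the second kind defines a $\QQ$-group
$$R\longmapsto\{g\in (B\otimes_\QQ R)^\times:\ g^\#g\in R^\times\}.$$
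We fix such a group $G$ with $B=M_n(F)$, which is definite at infinity and quasi-split at all finite places. We assume the Hasse principle $\ker^1(\QQ,G)=1$; it holds for instance if $n$ is even or $[F^+:\QQ]$ is odd.

For $a\in\ZZ^\Sigma$, let $G_a$ be the inner form of $G$ with the following local behaviour.
\begin{itemize}
\item Its algebra $B_a$ has invariant $a_w/n$ at $w\in\Sigma$, and $-a_w/n$ at $\overline w$.
\item It agrees with $G$ at the other finite places of $F^+$.
\item It is definite at infinity if $\sum_w a_w$ is even. If $\sum_wa_w$ is odd, it has signature $(1,n-1)$ at $\tau_0$ and is definite at the other infinite places.
\end{itemize}
We call $a$ {\it even} or {\it odd} accordingly. These forms exist and are unique by the classification in \cite[\S2]{Cl}: there is no global obstruction for odd $n$, and a single parity condition for even $n$.

We fix an even $a'$ such that {\it $B_{a'}$ is a division algebra at some place of $\Sigma$}, and we put $G'=G_{a'}$. Up to this condition, $G'$ is an arbitrary definite inner form which agrees with $G$ outside $\Sigma$. It may be split at the other places of $\Sigma$.

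Let $w\in\Sigma$, $\ell=\ell_w$ and $u=w_{|E}$. Then
$$G_a(\QQ_\ell)=\QQ_\ell^\times\times B_{a,w}^\times\times\prod_{v|u,\ v\neq w}\GL_n(\QQ_\ell).$$
At $\ell$ we always take the level $\ZZ_\ell^\times\times I_w\times\prod\GL_n(\ZZ_\ell)$, where $I_w$ is an Iwahori subgroup. For a parahoric subgroup $P\supsetneq I_w$, summation over $P/I_w$ is called a {\it trace at $w$}. An irreducible representation contains a nonzero $I_w$-fixed vector killed by all these traces if and only if it is an unramified twist of the Steinberg representation \cite{Bo}.

The groups $G_a(\AAA_f^\Sigma)$ are isomorphic to each other through isomorphisms of algebras with involution. Section \ref{geometry} provides such isomorphisms, and we use them to transport levels. At the primes split in $E$ they are unique up to conjugation.

\subsection{New forms and their completions}

For even $a$, let $\A_a$ be the module of locally constant $\ZZ_p$-valued functions on $G_a(\QQ)\backslash G_a(\AAA_f)$ with the above level at the $\ell_w$. An irreducible representation of $G_a(\AAA_f)$ is {\it new} if it is infinite dimensional and is an unramified twist of Steinberg at each $w\in\Sigma$. Let $\A_a^\new\subset \A_a$ be the saturated submodule of forms lying in the sum of the new representations. By strong approximation, an automorphic representation is one dimensional as soon as $G_a^\der(\AAA_f^\Sigma)$ acts trivially on it.

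Fix a compact open subgroup $U^p$ away from $p$ and the $\ell_w$. We define
$$\Pi_a=p\textrm{-adic completion of }(\A_a^\new)^{U^p},\qquad \Pi=\Pi_0,\qquad \Pi'=\Pi_{a'}.$$
These are admissible lattices for $G(\QQ_p)$, closed and saturated in the completed cohomology of \cite{Em06}.

Let $S$ be a finite set of primes containing $p$, the $\ell_w$ and the primes ramified in $F$, outside which $U^p$ is hyperspecial. Let $\HH$ be the spherical Hecke algebra over $\ZZ_p$ at the primes outside $S$ which split in $E$. For a place $v$ of $F$ of degree one and prime to $S$, let $H_v(X)\in\HH[X]$ be the Hecke polynomial attached to the cocharacter of signature $(1,n-1)$ at $\tau_0$ and $(0,n)$ at the other embeddings extending ${\tau_0}_{|E}$. It is monic of degree $n$.

\subsection{Galois representations}\label{galois}

Let $\lambda:\HH\to\Qbar_p$ be an eigensystem occurring in $(\A_0^\new)^{U^p}$. There is a continuous representation $r_\lambda:\Gamma_F\to\GL_n(\Qbar_p)$, unramified outside $S$, such that:
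\begin{itemize}
\item $\Frob_v$ has characteristic polynomial $\lambda(H_v)$;
\item $r_\lambda$ is irreducible, and at each $\w\in\Sigma\cup\overline\Sigma$ its Weil--Deligne representation is an unramified twist of the special representation of dimension $n$.
\end{itemize}
Indeed, the base change to $\GL_n$ \cite[Cor.~5.3]{La} is Steinberg at $\Sigma$, hence cuspidal. One applies \cite[VII.1]{HT} and \cite[Thm.~1.2, Cor.~1.3]{TY} to it, and twists by the character coming from the centre. In particular $r_\lambda(\nu_\w)$ has rank one. Moreover $r_\lambda$ stays irreducible on every open subgroup, since the restriction is semisimple and contains a regular unipotent element.

Let $\TT$ be the inverse limit, over the levels at $p$, of the $\ZZ_p$-algebras generated by the coefficients of the $H_v$ acting on $(\A_0^\new)^{U^p}$. It acts on $\Pi$, and it is semilocal by admissibility. By the Chebotarev theorem, the $r_\lambda$ glue to an $n$-dimensional determinant of $\Gamma_F$ with values in $\TT$, in the sense of \cite{Ch14}. We write
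$$\tr:\ZZ[\Gamma_F]\longrightarrow\TT$$
for its trace. By {\it loc.~cit.}, $\TT$ is noetherian, and each prime ideal $x$ has an associated semisimple representation $r_x$ over an algebraic closure of its residue field.

\smallskip

{\bf Definition:} A prime ideal $x$ of $\TT$ is {\it regular} if $r_x$ is irreducible and $r_x(\nu_\w)\neq0$ for all $\w\in\Sigma\cup\overline\Sigma$.

\smallskip

The kernels of the eigensystems $\lambda$ above are regular.

\section{Geometric preliminaries}\label{geometry}

\subsection{Cohomology of the simple Shimura varieties}

Call $c\in\ZZ^\Sigma$ {\it simple} if it is odd and has a coordinate prime to $n$. Then $B_c$ is a division algebra, and $G_c$ defines a tower $X_c$ of smooth projective varieties of dimension $d$ over $F$ \cite{Ko}. Put $H_c=\varinjlim H^d(X_{c,\overline F},\ZZ_p)$, where the level at the $\ell_w$ is fixed as in \S\ref{groups}.

For an irreducible representation $\pi$ of $G_c(\AAA_f)$, let $W^i(\pi)$ be its multiplicity space in the degree $i$ cohomology of the full tower, with $\Qbar_p$-coefficients. Put $W(\pi)=W^d(\pi)$. Then $H_c\otimes\Qbar_p$ is the direct sum, over $\pi$, of $W(\pi)$ tensored with the invariants of $\pi$. Let $H_c^\new$ be the sum of the terms with $\pi$ new. We use two results.
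\begin{itemize}
\item (Kottwitz \cite[Thm.~1]{Ko}) There is a constant $m(\pi)$ such that, for almost all $v$ of degree one, the trace of $\Frob_v$ on $\sum_i(-1)^iW^i(\pi)$ is $m(\pi)$ times the sum of the roots of $H_v$ evaluated at $\pi$.
\item (Wedhorn \cite{We}) For almost all $v$ lying over primes totally split in $F$, one has $H_v(\Frob_v)=0$ on $W(\pi)$.
\end{itemize}

\begin{lemma}\label{kottwitz}
i) Let $c,c'$ be simple, and let $\pi,\pi'$ be representations of $G_c(\AAA_f)$ and $G_{c'}(\AAA_f)$ with the same Hecke polynomials at almost all $v$. If $W(\pi)$ and $W(\pi')$ are nonzero, they have the same irreducible constituents.

ii) If these polynomials are those of an eigensystem $\lambda$ as in \S\ref{galois}, then $W(\pi)$ is a direct sum of copies of $r_\lambda$.
\end{lemma}

{\it Proof:} Each $W^i(\pi)$ is pure of weight $i$, so there is no cancellation in Kottwitz's formula. The Chebotarev theorem then gives i), and shows in ii) that all constituents of $W(\pi)$ are isomorphic to $r_\lambda$.

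It remains to split a subquotient of length two. We view it as a deformation $\tilde r$ of $r_\lambda$ over $\Qbar_p[\varepsilon]$. Choose an open subgroup $\Gamma\subset\Gamma_F$ which fixes the Galois closure of $F$ and such that $r_\lambda(\Gamma)$ has connected Zariski closure. All powers of a Frobenius element at a place of $\Sigma$ have distinct eigenvalues in $r_\lambda$. So the elements with distinct eigenvalues form a dense open subset of $\Gamma$, and the Frobenius elements among them are dense.

By Wedhorn's relation, almost every such Frobenius element acts semisimply on $\tilde r$. Its eigenvalues in $\Qbar_p[\varepsilon]$ therefore lie in $\Qbar_p$. Hence $\tilde r$ and $r_\lambda$ have the same trace on $\Gamma$. As ${r_\lambda}_{|\Gamma}$ is irreducible, the deformation is trivial on $\Gamma$, and then on $\Gamma_F$ by averaging. $\square$

\subsection{The special fibre}\label{fibre}

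Fix a simple $c$, a place $w\in\Sigma$ and $\w\in\{w,\overline w\}$. Put $\ell=\ell_w$, $k=\overline\FF_\ell$ and $\breve\ZZ=W(k)$. We consider the model of $X_c$ over $\mathcal O_{F,\w}$ defined in \cite[Ch.~6]{RZ96}, at a sufficiently small level prime to $\ell$, and extend scalars to $\breve\ZZ$. It classifies chains of polarized abelian schemes with an action of a maximal order of $B_c^{\rm op}$. It is proper because $B_c$ is a division algebra, and its generic fibre is $X_c$ by the Hasse principle.

The $\ell$-divisible group is the product of its parts at the places $v|\ell$ of $F$. For $v\neq\w$ above $\w_{|E}$ these parts are \'etale, and the parts at the conjugate places are determined by duality. So only the part at $\w$ matters.

Write $B_{c,\w}^{\rm op}=M_m(\Delta)$, with $\Delta$ of index $e$ and $n=me$. Cut the $\w$-part of the de Rham homology of the chain by a primitive idempotent of $M_m$, and by one embedding into $\breve\ZZ$ of the unramified subring of degree $e$ of $\Delta$. This gives a chain of vector bundles of rank $n$, with $n$ steps in a period. By the determinant condition, each of them has a Lie quotient of rank one.

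The local model \cite[Ch.~3]{RZ96} is thus that of the Drinfeld case (see also \cite{Go} and \cite[\S3]{TY}). Its local equation is
$$x_0x_1\cdots x_{n-1}=\ell,$$
where the $x_j$ are the transition maps between the Lie quotients. The model is strictly semistable, and its special fibre is the union of the smooth divisors $D_j=\{x_j=0\}$, $j\in\ZZ/n$. The numbering is preserved by the action of $G_c(\AAA_f^\ell)$. Set
$$Y=\bigcap_jD_j,\qquad C_i=\bigcap_{j\neq i}D_j.$$
Then $Y$ is finite, and $C_i$ is a disjoint union of smooth proper curves.

If $I_w$ is replaced by a strictly larger parahoric subgroup, the chain has fewer than $n$ steps. The same description then gives a semistable model with at most $n-1$ branches through any point.

At a $k$-point, the same construction applied to covariant Dieudonn\'e modules gives a complete lattice chain $(L_j)_{j\in\ZZ}$ in an $n$-dimensional $\breve\ZZ[1/\ell]$-space $N$, with $L_j\subset L_{j+1}$ and $L_{j-n}=\ell L_j$. Composing the Verschiebung with a suitable power of a uniformizer of $\Delta$ gives a semilinear bijection $V$ of $N$. It satisfies
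$$VL_j\subset L_{j+r+1}\quad\textrm{with colength one},$$
for an integer $r$ such that $(r+1)/n$ is, up to a universal sign, the invariant of $B_{c,\w}$. After renumbering, the point lies on $D_j$ if and only if $VL_j=L_{j+r}$. It is basic if and only if $(N,V)$ is isoclinic.

Let $(e_w)_{w\in\Sigma}$ be the standard basis of $\ZZ^\Sigma$.

\begin{lemma}\label{deepest}
There is an even element $c(\w)\in\{c+e_w,\,c-e_w\}$, and an isomorphism $G_{c(\w)}(\AAA_f^\ell)\simeq G_c(\AAA_f^\ell)$, for which the tower $Y$ is equivariantly isomorphic to the tower of Shimura sets of $G_{c(\w)}$ with the level of \S\ref{groups} at $\ell$. The sign depends only on $\w$, and $w$ and $\overline w$ give opposite signs.
\end{lemma}

{\it Proof:} The points of $Y$ are basic. Basic points exist: reduce a special point whose torus is elliptic at $\ell$. By \cite[Thm.~6.30]{RZ96}, the set of basic points of level $K^\ell$ is
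$$I(\QQ)\backslash\big(\breve{\mathcal M}(k)\times G_c(\AAA_f^\ell)/K^\ell\big).$$
Here $\breve{\mathcal M}$ is the Rapoport--Zink space, and $I$ is a definite inner form of $G_c$. It agrees with $G_c$ at the finite places away from $\ell$, and $I(\QQ_\ell)$ is the automorphism group of the isocrystal with its structures.

The $\w$-factor of $I(\QQ_\ell)$ is $J=\mathrm{Aut}(N,V)$. Since $V$ is isoclinic of slope $-r/n$, the invariant of $J$ is obtained from that of $B_{c,\w}$ by replacing $r+1$ with $r$. The invariants at $w$ and $\overline w$ are opposite, so $I\simeq G_{c\pm e_w}$ with signs as stated.

An isoclinic $(N,V)$ of this slope contains a chain with $VL_j=L_{j+r}$ for all $j$. By Lang's theorem for the Iwahori group, $J$ acts transitively on these chains, and the stabilizers are Iwahori subgroups. The other factors of $\breve{\mathcal M}(k)$ are $\QQ_\ell^\times/\ZZ_\ell^\times$ and copies of $\GL_n(\QQ_\ell)/\GL_n(\ZZ_\ell)$. $\square$

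\smallskip

Put $a=c(\w)$. For a connected component $C$ of some $C_i$, we view the characteristic function $1_C$ of $C\cap Y$ as an automorphic form on $G_a$. Let $g=\gcd(r,n)$, so that $J$ is $\GL_g$ of a division algebra.

\begin{lemma}\label{curves}
i) If $g>1$, the nonempty sets $C\cap Y$ are exactly the fibres of the projections from $Y$ to the Shimura sets of level $P$, where $P$ runs through the parahoric subgroups which are minimal among those strictly containing $I_w$.

ii) If $g=1$, each $1_C$ is invariant under $G_a^\der(\AAA_f)$.
\end{lemma}

{\it Proof:} i) Let $(L_j)$ be a chain giving a point of $Y$, and fix $i$. The stabilizer $P_i\subset J$ of the subchain $(L_j)_{j\not\equiv i \bmod g}$ is a parahoric subgroup as in the statement, and all of them arise in this way.

Choose any lattice $L'$ strictly between $L_{i+r-1}$ and $L_{i+r+1}$. Keep the subchain, and replace $L_{i+hr}$ by $V^{h-1}L'$ for $1\leq h\leq n/g$, extending by periodicity. The new chain $(L'_j)$ satisfies $VL'_j=L'_{j+r}$ for $j\not\equiv i\bmod n$, and $VL'_i\subset VL_{i+1}=L'_{i+r+1}$. It therefore defines a point of $C_i$.

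By Dieudonn\'e theory over perfect rings \cite[Thm.~D]{Lau}, letting $L'$ vary gives a morphism from the perfection of $\PP^1_k$ to $C_i$. It is not constant, so its image is the component through the given point. The members of the family which lie over $Y$ are the $V$-stable chains extending the subchain. They form a single $P_i$-orbit.

\smallskip

ii) We first show that no point of $C_i\setminus Y$ is basic. Suppose that one is, and work in the building of $\PGL(N)$. The map $V$ fixes an alcove $A_0$, and it acts on the affine Dynkin diagram by the rotation $\theta$ by $r$, which is transitive. The alcove $A$ of our point is distinct from $VA$, and is $s$-adjacent to it for some simple reflection $s$.

Let $y$ be the Weyl distance from $A_0$ to $A$. The Weyl distance from $A_0$ to $VA$ is $\theta(y)$, which has the same length as $y$. By adjacency, this forces $\theta(y)=y$ and $ys<y$. Then every simple reflection is a descent of $y$, which is impossible in an infinite Coxeter group.

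Now let $C$ be the component of $C_i$ through a point $z\in Y$. Choose a prime $q\neq\ell$, totally split in $F$, at which the level is hyperspecial. The geometric monodromy of the $q$-adic Tate module on $C$ has infinite image in $G_c^{\rm ad}(\QQ_q)$. To see this, suppose the contrary and descend $C$ and $z$ to a finite field. A power of the Frobenius at the basic point $z$ is central, so the arithmetic monodromy also has finite image in the adjoint group. At every closed point of $C$, a power of Frobenius then lies in $F$, so that the point is basic. This contradicts the first step.

Lift $z$ to the tower obtained by shrinking the level at $q$. Let $Z\subset G_c(\QQ_q)$ be the stabilizer of the component through the lift. It is a closed subgroup, and it contains the geometric monodromy group. It also contains the stabilizer $Z_0$ of the lift, which is a cocompact lattice by Lemma \ref{deepest}.

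By Borel density, $\mathrm{Lie}(Z)$ is an ideal. It is not central, so $Z$ meets some factor $\SL_n(\QQ_q)$ of the derived group in an open subgroup. This subgroup is normalized by $Z_0$, whose image in the corresponding $\PGL_n(\QQ_q)$ is unbounded. It is thus noncompact, hence equal to $\SL_n(\QQ_q)$ by the theorem of Tits \cite{Pr}.

So $z\cdot\SL_n(\QQ_q)\subset C$, and strong approximation gives $z\cdot G_a^\der(\AAA_f)\subset C$. This holds for every $z$, which proves ii). $\square$

\subsection{The monodromy maps}

We keep the same notation.

\begin{prop}\label{sp}
There are $G(\AAA_f^\Sigma)$-equivariant $\ZZ_p$-linear maps
$$\alpha_\w:\A_a\longrightarrow H_c,\qquad\beta_\w:H_c\longrightarrow\A_a,\qquad\textrm{with}\quad\alpha_\w\beta_\w=\nu_\w.$$
After extension of scalars to $\Qbar_p$, they respect the new parts, and $\alpha_\w$ is injective on the new part. Its image on the new part is $\nu_\w H_c^\new$, which is also the part of $H_c^\new$ of Frobenius weight $0$ at $\w$.
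\end{prop}

{\it Proof:} Let $D^{(h)}$ be the disjoint union of the intersections of $h+1$ of the $D_j$. We use the weight spectral sequence with $\ZZ_p$-coefficients (\cite{RZ82}, \cite[\S2]{Sa}):
$$E_1^{i,j}=\bigoplus_{h\geq\max(0,-i)}H^{j-2h}(D^{(i+2h)})(-h)\ \Longrightarrow\ H^{i+j}(X_{c,\overline F}).$$
Its extreme terms are $E_1^{d,0}=H^0(Y)$ and $E_1^{-d,2d}=H^0(Y)(-d)$. The operator $\gamma_\w-1$ shifts the filtration by two steps. If the Tate twist is trivialized by $\gamma_\w$, then its $d$-th power induces the identity between the extreme terms, up to a sign.

Let $\alpha_\w$ and $\beta_\w$ be the two edge maps, the sign being absorbed in $\beta_\w$. Then $\alpha_\w\beta_\w=\nu_\w$. The spectral sequence is functorial for \'etale maps preserving the numbering of the divisors. So the two maps are compatible with all changes of level prime to $\ell$, and with the action of $G_c(\AAA_f^\ell)$.

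Now invert $p$. The term $E_1^{i,j}$ is pure of weight $j$, so the spectral sequence degenerates at $E_2$ and the image of $\alpha_\w$ is the part of weight $0$. The differential arriving at $E_1^{d,0}$ is the restriction from the $C_i$ to $Y$, and the one leaving $E_1^{-d,2d}$ is the Gysin map, with signs depending only on $i$. Therefore
$$\ker\alpha_\w=\textrm{span of the }1_C,\qquad \mathrm{im}\,\beta_\w=(\ker\alpha_\w)^\perp$$
for the standard pairing on functions on $Y$. These two subspaces are defined over $\QQ$, where the pairing is positive definite, so they are complementary. Hence $\mathrm{im}\,\alpha_\w=\mathrm{im}\,\nu_\w$. By Lemma \ref{curves}, the new forms are orthogonal to all the $1_C$, so $\alpha_\w$ is injective on them.

It remains to see that the new parts are respected. By equivariance, both maps preserve infinite dimensionality, as well as the vanishing of the traces at the places other than $w$. The image of $\beta_\w$ is killed by the traces at $w$: this follows from Lemma \ref{curves} i) if $g>1$, and there are no such traces if $g=1$.

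At a larger parahoric level the model has at most $d$ branches through any point, so $\nu_\w$ kills its cohomology. Since traces commute with the Galois action, the traces at $w$ kill $\mathrm{im}\,\nu_\w=\mathrm{im}\,\alpha_\w$.

Finally, $H^\new_c$ is a Galois-stable direct summand. So the image under $\alpha_\w$ of the new forms is contained in $\nu_\w H_c^\new$, and it contains $\alpha_\w\beta_\w H_c^\new=\nu_\w H_c^\new$. $\square$

\section{The correspondence at finite level}

\subsection{One step}

A {\it step} is a triple $(a,c,b)$ in $\ZZ^\Sigma$, with $c$ odd, such that $a-c$ and $b-c$ are of the form $\pm e_w$ and such that the three elements
$$c,\qquad c^\flat=c+a-b,\qquad c^\sharp=c+b-a$$
are simple. By Lemma \ref{deepest}, there are $\w_1,\w_2\in\Sigma\cup\overline\Sigma$ with $a=c(\w_1)$ and $b=c(\w_2)$. Then $a=c^\flat(\w_2)$ and $b=c^\sharp(\w_1)$.

Write $\alpha_i,\beta_i,\nu_i$ for the objects attached to $c$ and $\w_i$. For $\sigma,\sigma'\in\Gamma_F$, set
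$$j_\sigma=\beta_2\circ\sigma\circ\alpha_1:\A_a^\new\to\A_b^\new,\qquad j'_{\sigma'}=\beta_1\circ\sigma'\circ\alpha_2:\A_b^\new\to\A_a^\new.$$
These maps are defined over $\ZZ_p$ and commute with $G(\AAA_f^\Sigma)$.

\begin{prop}\label{step}
i) At each level, the same eigensystems occur in $\A_a^\new$ and in $\A_b^\new$.

ii) Let $\lambda$ be one of them, and assume that it also occurs in $\A_0^\new$. On the $\lambda$-eigenspaces, both $j'_{\sigma'}j_\sigma$ and $j_\sigma j'_{\sigma'}$ are multiplication by the trace of $r_\lambda(\nu_1\sigma'\nu_2\sigma)$.
\end{prop}

{\it Proof:} i) Let $\lambda$ occur in $\A_a^\new$. Proposition \ref{sp}, applied to $(c,\w_1)$, gives a new representation $\pi$ of $G_c(\AAA_f)$ of the given level, with eigensystem $\lambda$ and $W(\pi)\neq0$. Applied to $(c^\flat,\w_2)$, it gives a representation $\pi^\flat$ of $G_{c^\flat}(\AAA_f)$ with eigensystem $\lambda$, such that the weight $0$ occurs in $W(\pi^\flat)$ at $\w_2$.

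By Lemma \ref{kottwitz} i), this weight occurs in $W(\pi)$ too. Hence $\nu_2=\alpha_2\beta_2$ is nonzero on the $\pi$-part of $H_c^\new$, and $\lambda$ occurs in $\A_b^\new$. The converse is proved in the same way, using $c^\sharp$.

ii) A rank one endomorphism $\nu$ satisfies $\nu A\nu=\mathrm{trace}(\nu A)\,\nu$ for every $A$. By Lemma \ref{kottwitz} ii), on the $\lambda$-eigenspace of $H_c^\new$ we therefore have
$$\nu_1\sigma'\nu_2\sigma\,\nu_1=t\,\nu_1,\qquad t=\mathrm{trace}\ r_\lambda(\nu_1\sigma'\nu_2\sigma).$$
The image of $\alpha_1$ is that of $\nu_1$, so
$$\alpha_1\,j'_{\sigma'}j_\sigma=\nu_1\sigma'\nu_2\sigma\,\alpha_1=t\,\alpha_1.$$
As $\alpha_1$ is injective on new forms, $j'_{\sigma'}j_\sigma=t$. The other composite is computed by exchanging the indices. $\square$

\subsection{Chains}

\begin{lemma}\label{chain}
One can go from $G$ to $G'$ by a finite sequence of steps.
\end{lemma}

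{\it Proof:} Choose $w_1\in\Sigma$ with $a'_{w_1}$ prime to $n$, and choose $w_2\neq w_1$. If $n$ is even, $a'_{w_1}$ is odd. If $n$ is odd, we may make it odd by adding $n(e_{w_1}+e_{w_2})$ to $a'$, which does not change $G'$.

Begin with $(0,\ e_{w_2},\ e_{w_1}+e_{w_2})$. This is a step, since $c^\flat=-e_{w_1}$ and $c^\sharp=e_{w_1}+2e_{w_2}$. Next move the $w_1$-coordinate to $a'_{w_1}$, two units at a time. Finally move the other coordinates to their values in $a'$, which takes an even number of unit moves.

In the second stage, all the elements involved have $w_2$-coordinate $1$. In the third, they have $w_1$-coordinate $a'_{w_1}$. So the odd ones are simple. $\square$

\smallskip

We fix such a chain, and we identify $G(\AAA_f^\Sigma)$ with $G'(\AAA_f^\Sigma)$ by composing the isomorphisms of Lemma \ref{deepest} along it.

\section{The $p$-adic correspondence}

\subsection{The isomorphism}

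The algebra $\HH$ acts semisimply at finite level. By Proposition \ref{step} i), its images for the definite groups of the chain are thus canonically the same. In particular $\TT$ acts faithfully on each of the corresponding $\Pi_a$, and it is also the Hecke algebra of $\Pi'$.

\begin{thm}\label{main}
Let $x$ be a regular prime ideal of $\TT$. There are $\TT[G(\QQ_p)]$-linear maps $j:\Pi\to\Pi'$ and $j':\Pi'\to\Pi$, and an element $t\in\TT\setminus x$, such that $j'j=t$ and $jj'=t$. In particular:
\begin{itemize}
\item[i)] If $x$ is a regular point, of characteristic $0$ or $p$, then $\Pi[x]\simeq\Pi'[x]$ as representations of $G(\QQ_p)$. The same holds for the subspaces killed by any power of $x$.
\item[ii)] If $\m$ is a regular maximal ideal, then $\Pi_\m\simeq\Pi'_\m$ as $\TT_\m[G(\QQ_p)]$-modules.
\end{itemize}
\end{thm}

{\it Proof:} Consider a step $(a,c,b)$ of the chain. The maps $j_\sigma$ and $j'_{\sigma'}$ are integral, so they extend to the $p$-adic completions. By Proposition \ref{step} ii) and the density of the classical forms, the element
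$$\tr(\nu_1\sigma'\nu_2\sigma)\in\TT$$
links $\Pi_a$ and $\Pi_b$.

Since $r_x(\nu_1)$ and $r_x(\nu_2)$ are nonzero, the bilinear form
$$(A,A')\longmapsto\mathrm{trace}\big(r_x(\nu_1)\,A'\,r_x(\nu_2)\,A\big)$$
on $n\times n$ matrices is nonzero. By Burnside's theorem, $r_x(\Gamma_F)$ spans the matrix algebra. We can therefore choose $\sigma,\sigma'$ with $\tr(\nu_1\sigma'\nu_2\sigma)\notin x$.

Let $t$ be the product of these elements along the chain. It links $\Pi$ and $\Pi'$, and $t\notin x$. Assertions i) and ii) follow, because $t$ acts invertibly on the modules in question. $\square$

\subsection{Arbitrary points}

\begin{thm}\label{constituents}
Let $x$ be any point of $\TT$, of characteristic $0$ or $p$. The representations $\Pi[x]$ and $\Pi'[x]$ of $G(\QQ_p)$ have the same irreducible subquotients and the same Gelfand--Kirillov dimension. One has finite length if and only if the other does.
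\end{thm}

{\it Proof:} The eigensystems $\lambda$ of \S\ref{galois} are regular. By Theorem \ref{main}, each of them is nonzero on some linking element. With the notation of Proposition \ref{AR}, $\mathfrak a\Pi[1/p]$ thus contains all the locally constant new forms, and these are dense. The same holds for $\Pi'$, so that proposition applies. $\square$

\section{Some consequences, remarks and questions}

\subsection{Eigenvarieties}

Assume that $p$ splits in $E$. Let $T$ be the diagonal torus of $G(\QQ_p)$, with maximal compact subgroup $T_0$, and let $N_0$ be the group of integral upper unipotent matrices. For a character $\kappa$ of $T_0$, the new overconvergent forms of weight $\kappa$ are the locally analytic vectors of $\Pi[1/p]$ which are fixed by $N_0$ and on which $T_0$ acts by $\kappa$ (compare \cite{Lo}). They carry an action of $\TT$ and of the Atkin--Lehner operators at $p$. The dual of Emerton's Jacquet module defines a coherent sheaf, whose support is the eigenvariety \cite{Em06}.

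These constructions are $\TT$-linear functors of $\Pi$. Theorem \ref{main} therefore gives:

\begin{cor}
i) Over the regular locus, the new eigenvarieties of $G$ and $G'$ are isomorphic, nilpotent elements included, and their coherent sheaves are locally isomorphic.

ii) After localization at a regular maximal ideal, the whole spaces of new overconvergent forms of weight $\kappa$ for $G$ and $G'$ are isomorphic as topological Hecke modules, for every $\kappa$. This includes the forms of infinite slope.
\end{cor}

\subsection{Shimura varieties}

Let $c$ be the odd member of a step of the chain. Let $\widehat H_c$ be the $p$-adic completion of the new part of $H_c^{U^p}/\textrm{torsion}$. Proposition \ref{sp} and Lemma \ref{kottwitz} show that the eigensystems of $\TT$ occur in it. We keep only those, so that $\TT$ acts on $\widehat H_c$.

\begin{prop}
Let $x$ be a regular point of characteristic $0$. After a finite extension of scalars,
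$$\widehat H_c[x]\simeq r_x\otimes\Pi[x]$$
as representations of $\Gamma_F\times G(\QQ_p)$.
\end{prop}

{\it Proof:} By Lemma \ref{kottwitz} ii) and density, $\TT[\Gamma_F]$ acts on $\widehat H_c$ through its Cayley--Hamilton quotient. The fibre of this quotient at $x$ becomes $\mathrm{End}(r_x)$ after an extension of scalars \cite[Thm.~2.22]{Ch14}. Since $r_x(\nu_1)$ has rank one, we get $\widehat H_c[x]\simeq r_x\otimes\nu_1\widehat H_c[x]$.

The argument of Proposition \ref{step} gives
$$\nu_1\sigma\alpha_1=\tr(\nu_1\sigma)\,\alpha_1,\qquad \beta_1\sigma\alpha_1=\tr(\nu_1\sigma).$$
Choose $\sigma$ with $\tr(\nu_1\sigma)\notin x$. Then $\alpha_1$ embeds $\Pi_a[x]$ into $\nu_1\widehat H_c[x]$, and it is onto because $\nu_1=\alpha_1\beta_1$. Finally $\Pi_a[x]\simeq\Pi[x]$, by the proof of Theorem \ref{main}. $\square$

\medskip

{\it Remarks:} i) The maps $j$ and $j'$ are defined for all tame levels at once, and they commute with $G(\AAA_f^\Sigma)$. At a regular maximal ideal, the elements $\sigma,\sigma'$ can be chosen in terms of the residual representation alone. The isomorphism is thus compatible with the addition of Taylor--Wiles primes.

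\smallskip

ii) Theorem \ref{constituents} says nothing about multiplicities, and one should not expect Theorem \ref{main} to hold at every point. For quaternion algebras, mod $p$ multiplicities can depend on the discriminant when the residual representation is unramified at a prime dividing it \cite{Ma}.

\subsection{Questions} ${}^{}$

\smallskip

(Q1) Do the theorems hold for every discrete series type at $\Sigma$? Compactly supported classes on the basic Rapoport--Zink space provide candidates for $\alpha_\w$. One would need the analogue of the injectivity in Proposition \ref{sp}.

\smallskip

(Q2) Is $\Pi[x]$ unchanged by a base change in which the places above $p$ split? This seems the next case of the expectation \cite{CEGGPS} that it is purely local.

\end{document}
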